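# Counting Matroid Bases and Estimating Network Reliability after Sparsification

Claude

*Autonomous unpublished manuscript*

**Abstract.** The number of bases of a matroid and the reliability of a network are usually estimated from many random draws, each costing about as much as reading the ground set. Yet a typical draw may contain very few of the $m$ elements. Must every draw pay for all of them? We show that it need not when the generating polynomial is log-concave. If a draw has expected size at most $k$, then after preprocessing, each further draw reduces to polylogarithmically many problems on $\tilde O(k)$ elements. This near-optimal sparsification was previously known for strongly Rayleigh distributions. We combine it with a debiased subsampling estimator whose variance bound depends on errors in estimated marginals only at second order. The resulting algorithm counts the bases of any rank-$r$ matroid within a factor $1\pm\varepsilon$ using $\tilde O(m+r^2/\varepsilon^2)$ independence queries. It also estimates the all-terminal reliability of a graph with $n$ vertices and $m$ edges in time $\tilde O(m+n^2/\varepsilon^2)$, for arbitrary failure probabilities. These bounds improve on $\tilde O(mr/\varepsilon^2)$ and $\tilde O(mn/\varepsilon^2)$. At fixed accuracy, the second is nearly linear on dense graphs.

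## 1 Introduction

A fast sampler is most useful for counting when its work can be shared across draws. The bases of a rank-$r$ matroid on $m$ elements can be approximately counted in polynomial time (Anari, Liu, Oveis Gharan and Vinzant, 2019). The tight mixing bound of Anari et al. (2021), combined with simulated annealing (Štefankovič, Vempala and Vigoda, 2009), leads to $\tilde O(r/\varepsilon^2)$ draws at $\tilde O(m)$ queries each. But a basis has only $r$ elements. Can we pay for the ground set once, and then pay for each draw only in proportion to its size? This paper shows that we can, for every matroid.

Domain sparsification approaches this question by restricting each draw to a small random subset of the ground set. Anari and Dereziński (2020) use subsets of size about $r^2$ for distributions with log-concave generating polynomials. They count bases in time $(m+\varepsilon^{-2})\operatorname{poly}(r,\log m)$; see also Anari, Dereziński, Vuong and Yang (2022). Anari, Liu and Vuong (2022), henceforth ALV, reach the near-optimal size $\tilde O(r)$ for strongly Rayleigh distributions, which include spanning trees and determinantal processes. Their argument uses negative correlation, which fails for general matroids (Seymour and Welsh, 1975). To our knowledge, the general log-concave case has remained open.

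We show that log-concavity suffices, even without homogeneity. The main step is an inequality for the off-diagonal part of one row of the covariance matrix. It implies that rescaled marginals stay bounded as the ground set is thinned: the first-order effects of deletions cancel, and the inequality controls the second-order effects.

Fast sampling does not immediately give fast counting. Annealing visits about $\sqrt r$ distributions, and preprocessing each of them would cost $\tilde O(m\sqrt r)$ in total. We therefore first shrink the ground set to $\tilde O(r^{3/2}/\varepsilon)$ elements with a debiased estimator that nearly preserves the count. The total cost becomes $\tilde O(m+r^2/\varepsilon^2)$.

As an application, we revisit all-terminal network reliability. Guo and Jerrum (2019) gave the first fully polynomial approximation scheme. The best earlier bound known to us is $\tilde O(mn/\varepsilon^2)$, for failure probabilities bounded away from one (Chen, Guo, Zhang and Zou, 2024). We obtain $\tilde O(m+n^2/\varepsilon^2)$ without that restriction. On dense graphs, this lowers the cost from $\tilde O(n^3)$ to $\tilde O(n^2)$ at fixed accuracy.

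Our sampling analysis follows the plan of ALV, who deduce average-case entropy contraction from concentration of marginals. We give a continuous-time version of their contraction argument and replace their concentration argument. The walk is a form of the field dynamics of Chen, Feng, Yin and Zhang (2021), viewed as a localization process as in Chen and Eldan (2022).

Finally, our estimator extends the $n^{3/2}$-edge determinant-preserving sparsifiers of Durfee et al. (2017) to log-concave polynomials. A similar Poisson correction appears in the determinantal sampler of Dereziński, Calandriello and Valko (2019). Estimating the marginals on a separate sample and cancelling their first-order effect is the principle behind debiased estimation in statistics (Chernozhukov et al., 2018).

Section 2 presents the model, the algorithms and their guarantees. Section 3 treats matroids and networks, and Section 4 concludes. All proofs are in the Supplement.

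Throughout, $[m]=\{1,\dots,m\}$ with $m\ge2$, $z^S=\prod_{i\in S}z_i$, and $\odot$ is the coordinatewise product. We write $\mathrm{KL}$ for relative entropy, $I(\cdot\,;\cdot)$ for mutual information, and $d(x,y)=x\log(x/y)-x+y$, with $0\log0=0$. The symbol $\tilde O$ hides powers of $\log(mM/(\varepsilon\delta))$, where $M$ is the number of requested draws and $\varepsilon,\delta\in(0,1/2]$ are accuracy parameters.

## 2 Theory

### 2.1 The model

Let $a(S)\ge0$, $S\subseteq[m]$, be coefficients that are not all zero, and define
$$g(z)=\sum_S a(S)z^S,\qquad Z=g(\mathbf 1),\qquad \mu(S)=\frac{a(S)}Z,\qquad p_i=\mathbb P_\mu(i\in S).$$
For $w\in[0,\infty)^m$ with $g(w)>0$, the *tilt* $\mu_w$ is given by $\mu_w(S)=a(S)w^S/g(w)$.

**Assumption 1 (Log-concavity).** The function $\log g$ is concave on $(0,\infty)^m$.

Every tilt inherits this property, by continuity if $w$ has zero coordinates. The next assumption describes our access to $g$. We verify it for matroids and networks in the proofs for Section 3.

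**Assumption 2 (Access).**

1. A number $k\ge1$ with $\mathbb E_\mu|S|\le k$ is known.
2. Given the $s$ nonzero coordinates of $w$, a routine either reports that $g(w)=0$ or returns a draw within total variation distance $\delta$ of $\mu_w$. Its cost is $\tilde O(s+1)$.
3. A coefficient $a(S)$ can be evaluated at cost $\tilde O(m)$.

**Remark 1 (Cost).** Cost means either oracle queries or running time. For running time, we count real arithmetic, elementary functions and uniform random numbers at unit cost.

### 2.2 The sparsified walk

Suppose for now that we know numbers $q_i\ge\max\{p_i,1/(2m)\}$, which we call *overestimates*. Put $K=\sum_iq_i$ and $\pi_i(t)=\min\{1,tq_i\}$. For a parameter $\tau$, one step of the walk from $S$ has two parts.

1. Form $T\supseteq S$ by adding each element $i$ independently with probability $\pi_i(\tau)$.
2. Draw the next state from $\mu_w$, where $w_i=\mathbf 1[i\in T]/\pi_i(\tau)$.

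**Theorem 1 (Near-optimal domain sparsification).** *Suppose Assumption 1 holds. Let $\tau\ge60$, $\Lambda=\log(2m+\tau)$ and $S_0\sim\mu$. Then the walk $(S_\ell)$ is stationary, $\mathbb E|T|\le(\tau+1)K$ at each step, and*
$$I(S_0;S_\ell)\le m e^{-\ell/\Lambda}+\Lambda^2m^2e^{-\tau/16}.$$

Thus $O(\log^2m)$ steps on $O(K\log m)$ elements produce a nearly independent draw. The theorem concerns a stationary start, which one call on the full ground set supplies to sufficient accuracy.

### 2.3 Sampling with estimated marginals

The cost of a draw is nearly linear in $K$, so the walk can finance the improvement of its own overestimates. Starting from $q=\mathbf 1$, each round doubles the number of draws and roughly halves their cost.

**Theorem 2 (Repeated sampling).** *Suppose Assumptions 1 and 2 hold. At cost $\tilde O(m+Mk)$, one can generate $M$ sets whose joint law is within total variation distance $\delta$ of $\mu^{\otimes M}$.*

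### 2.4 Motivating example: standard subsampling is too noisy for counting

Now let $q_i>0$ be arbitrary, again with sum $K$, and let $X_i\sim\operatorname{Poisson}(\lambda q_i)$ be independent. Since $g$ is multiaffine, the standard estimator $\hat Z^{\mathrm{std}}=g\big((X_i/(\lambda q_i))_i\big)$ is unbiased for $Z$. It involves at most $N=\sum_iX_i$ variables.

**Example 1 (Partition matroid).** Divide $[m]$ into $k$ equal blocks, and let $\mu$ choose one uniform element from each. Take $q=p$. Then $\hat Z^{\mathrm{std}}/Z$ is a product of $k$ independent copies of $\operatorname{Poisson}(\lambda)/\lambda$, with second moment $(1+1/\lambda)^k$. Bounded relative variance requires $\lambda=\Omega(k)$, and hence $\mathbb EN=\Omega(k^2)$, even though the marginals are known.

### 2.5 The debiased estimator

For $\lambda>1$, we remove the first-order fluctuation by defining
$$\hat g^{\mathrm{DB}}(z)=e^{K}\Big(1-\frac1\lambda\Big)^{N}g(W\odot z),\qquad W_i=\frac{X_i}{(\lambda-1)q_i}.$$

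**Proposition 1.** *Every coefficient of $\hat g^{\mathrm{DB}}$ is unbiased for the corresponding coefficient of $g$. If Assumption 1 holds and $p_i\le(\lambda-1)q_i$ for all $i$, then*
$$\log\frac{\mathbb E[\hat g^{\mathrm{DB}}(\mathbf 1)^2]}{Z^2}\le\frac1\lambda\sum_i\frac{(p_i-q_i)^2}{q_i}+\frac1{\lambda(\lambda-1)}\sum_i\frac{p_i^3}{q_i^2}.$$

The first term is quadratic in the error of $q$. At $q=p$ only the second term remains, so $\lambda$ of order $\sqrt k$ suffices. Moreover, $\hat g^{\mathrm{DB}}$ generates a tilt of $\mu$ unless it vanishes, so the construction can be repeated.

### 2.6 Sample-splitting and the final counting algorithm

Set
$$R=\lceil\log_2m\rceil,\qquad v=\frac{\varepsilon^2}{3200R},\qquad \kappa=200k,\qquad s_0=\frac{64\kappa^{3/2}}{\sqrt v}.$$
The algorithm maintains a polynomial, initially $g$, and discards variables whose weight becomes zero. While $s>s_0$ variables remain, it performs the following round.

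1. Put $\beta=\min\{\kappa/s,\ v/(128\kappa)\}$. Use Theorem 2 to draw $\lceil8\beta^{-1}\log(200mR)\rceil$ sets from the current distribution. Let $q_i=\hat p_i+\beta$, where $\hat p_i$ is the empirical frequency of $i$.
2. With fresh randomness, replace the polynomial by its debiased estimator, using $\lambda=s/(16\kappa)$.

It then estimates the value of the remaining polynomial at $\mathbf 1$ by annealing, as specified in Section S2.4.

**Theorem 3 (Counting).** *Suppose Assumptions 1 and 2 hold. At cost $\tilde O(m+k^2/\varepsilon^2)$, the algorithm returns $\hat Z$ with $\mathbb P(|\hat Z-Z|\le\varepsilon Z)\ge3/4$.*

Taking the median of $O(\log(1/\delta))$ runs raises the success probability to $1-\delta$.

## 3 Applications

### 3.1 Matroid bases

**Corollary 1.** *Let a matroid of rank $r\ge1$ on $m$ elements be given by an independence oracle, together with positive weights $y_i$. The sum $\sum_By^B$ over its bases can be estimated within a factor $1\pm\varepsilon$, with probability at least $3/4$, using $\tilde O(m+r^2/\varepsilon^2)$ queries and polynomial time. Moreover, $M$ independent weighted bases can be generated, up to total variation error $\delta$, using $\tilde O(m+Mr)$ queries.*

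The term $m$ is needed even in rank one, where distinguishing one non-loop from two takes $\Omega(m)$ queries.

### 3.2 Network reliability and forests

Let $G$ be a connected multigraph with $n$ vertices and $m$ edges. Each edge $e$ fails independently with probability $\phi_e\in(0,1)$. Let $S$ be the set of surviving edges and $\operatorname{comp}(S)$ the number of components of the resulting spanning subgraph. Define
$$\operatorname{Rel}_\gamma(G)=\mathbb E\big[\gamma^{\operatorname{comp}(S)-1}\big],\qquad0\le\gamma\le1,$$
with $0^0=1$. At $\gamma=0$ this is the all-terminal reliability. For $\gamma>0$ it is the random-cluster partition function divided by $\gamma$.

**Corollary 2.** *For every $\gamma\in[0,1]$, $\operatorname{Rel}_\gamma(G)$ can be estimated within a factor $1\pm\varepsilon$, with probability at least $3/4$, in time $\tilde O(m+n^2/\varepsilon^2)$. The bound is uniform in $\gamma$ and the failure probabilities. The same bound holds for counting the forests of $G$.*

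## 4 Conclusion

For log-concave generating polynomials with a nearly linear-cost sampler, the ground set has to be paid for only once, up to logarithmic factors. The remaining cost of sampling and counting depends on the expected size of a draw. We do not show that the term $k^2/\varepsilon^2$ is necessary. In particular, our reliability bound remains quadratic on sparse graphs.

---

# Supplementary Appendix

## S1 Technical details

### S1.1 Published results

The following results are used only for the corollaries.

**(F1) Log-concave polynomials.** The basis generating polynomial of a matroid is log-concave (Anari, Oveis Gharan and Vinzant, 2018). For a matroid on $s$ elements and $0<\gamma\le1$, the polynomial
$$\sum_A\gamma^{-\operatorname{rk}(A)}z_0^{s-|A|}z^A$$
is log-concave on the positive orthant. So is its polarization, in which $z_0^j$ is replaced by the average of the squarefree degree-$j$ monomials in $s$ new variables (Brändén and Huh, 2020).

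**(F2) Mixing.** Consider a distribution on $j$-element sets with a log-concave generating polynomial. Its *down-up walk* removes a uniform element and then adds an element with probability proportional to the weight of the resulting set. From any state in the support, it is within total variation distance $\delta$ of stationarity after $O(j\log(j/\delta))$ steps (Anari et al., 2021).

**(F3) Dynamic bridges.** Under edge insertions and deletions in an initially empty $n$-vertex graph, one can maintain a spanning forest with edge levels in $\{-1,\dots,\lfloor\log_2n\rfloor\}$, deterministically and in polylogarithmic amortized time. The bridges are exactly the forest edges of level $-1$. The forest and its levels change only through links, cuts and two kinds of path operation. One raises all levels below a given $i$ to $i$, and the other resets all levels at most $i$ to $-1$ (Holm, de Lichtenberg and Thorup, 2001; this formulation is from Holm, Rotenberg and Thorup, 2018).

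### S1.2 The observation process

Fix overestimates $q$. Let $S\sim\mu$, and let $U_1,\dots,U_m$ be independent uniform variables on $[0,1]$, independent of $S$. Put $t_1=2m+\tau$ and
$$T_t=S\cup\{i:U_i\le\pi_i(t)\},\qquad\tau\le t\le t_1.$$
Then $T_{t_1}=[m]$. The law of $T_t$ is
$$P_t(T)=\sum_{S\subseteq T}\mu(S)\prod_{i\in T\setminus S}\pi_i(t)\prod_{i\notin T}(1-\pi_i(t)).$$
Hence the law of $S$ given $T_t=T$ is the tilt with $w_i=\mathbf 1[i\in T]/\pi_i(t)$. We denote its marginals by $p_i(t,T)$.

Call $j$ *active* at time $t$ if $tq_j<1$, and let $A(t,T)$ be the set of active elements of $T$. The process $T_t$ is Markov. As $t$ increases, each absent active element $j$ is added at rate $\eta_j=q_j/(1-tq_j)$. For $j\in A(t,T)$ we have
$$\mathbb P(T_t=T,\ j\notin S)=P_t(T-j)\frac{tq_j}{1-tq_j},$$
and therefore
$$\eta_jP_t(T-j)=P_t(T)\,\frac{1-p_j(t,T)}t.\tag{S.1}$$
This identity holds for any law of $S$. It shows that in the reversed time $x=\log(t_1/t)$, each $j\in A(t,T)$ is deleted at rate $1-p_j(t,T)$.

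## S2 Proofs

### S2.1 Theorem 1

A step of the walk draws $T_\tau$ given $S$ and then redraws $S$ given $T_\tau$. This gives stationarity, and $\mathbb E|T_\tau|\le\sum_ip_i+\tau K\le(\tau+1)K$.

Let $Y$ be any finite-valued variable such that $(Y,S)$ is independent of the $U_i$. Define
$$h(t)=I(Y;S\mid T_t)=I(Y;S)-I(Y;T_t).$$
This function is continuous, and $h(t_1)=I(Y;S)$. Within this proof, write $p_j=p_j(t,T_t)$ and $p_j'=\mathbb P(j\in S\mid Y,T_t)$.

*Step 1 (Derivative of the information).* Fix a value of $Y$, let $P_t'$ be the corresponding conditional law of $T_t$, and put $f=P_t'/P_t$. Between the finitely many times $1/q_j$, both laws have constant supports and solve the same forward equation. Differentiation gives
$$\frac{d}{dt}\mathrm{KL}(P_t'\|P_t)=-\sum_T\sum_{j\in A(t,T)}\eta_j\,d\big(P_t'(T-j),\,f(T)P_t(T-j)\big).$$
Apply (S.1) to both laws, use the homogeneity of $d$, and average over $Y$. We obtain
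$$t\,h'(t)=\mathbb E\sum_{j\in A(t,T_t)}d(1-p_j',1-p_j).\tag{S.2}$$

*Step 2 (Typical observations).* For $y>0$, the ratio
$$\frac{d(x,y)}{(x-y)^2}=\int_0^1\frac{1-u}{y+u(x-y)}\,du$$
decreases in $x\ge0$. For $0<p<1$ and $0\le p'\le1$, it follows that
$$d(1-p',1-p)\le\frac{(p'-p)^2}{1-p}\le\frac{(1-p)\,d(p',p)}{d(1,p)}.$$
Call $T_t$ *typical* if $p_j\le8/t$ for all $j\in A(t,T_t)$. In that case $d(1,p_j)\ge\log(t/(8e))\ge\log(t/22)$. Terms with $p_j=0$ vanish. Lemma S1(b), applied to the law of $S$ given $T_t$, shows that typical observations contribute at most $h(t)/\log(t/22)$ to (S.2).

*Step 3 (Atypical observations).* Since $\mathbb E[p_j'\mid T_t]=p_j$,
$$\mathbb E[d(1-p_j',1-p_j)\mid T_t]\le-(1-p_j)\log(1-p_j)\le1.$$
By Lemma S2, atypical observations contribute at most $m^2e^{-\tau/16}$ to (S.2).

*Step 4 (Integration and iteration).* We have $\log(t/22)\ge1$ for $t\ge60$. Steps 1–3 therefore give
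$$\frac d{dt}\,\frac{h(t)}{\log(t/22)}\le\frac{m^2e^{-\tau/16}}t.$$
Integrating over $[\tau,t_1]$ yields $I(Y;S)/\Lambda\le h(\tau)+\Lambda m^2e^{-\tau/16}$, that is,
$$I(Y;T_\tau)\le(1-1/\Lambda)\,I(Y;S)+\Lambda m^2e^{-\tau/16}.$$
Take $(Y,S)=(S_0,S_\ell)$. By data processing, the right side bounds $I(S_0;S_{\ell+1})$. Iterating from $I(S_0;S_0)\le m$ proves the theorem. ∎

### S2.2 Theorem 2

*Step 1 (Sampling from given overestimates).* Run the walk from a fresh draw and keep every $\ell$-th state. With exact calls, the Markov property gives
$$\mathrm{KL}\big(\operatorname{law}(S_\ell,\dots,S_{M\ell})\,\big\|\,\mu^{\otimes M}\big)=(M-1)\,I(S_0;S_\ell).$$
By Theorem 1 and Pinsker's inequality, suitable $\tau=O(\log(mM/\delta))$ and $\ell=O(\log^2(mM/\delta))$ give total variation error at most $\delta/3$. Running each call at accuracy $\delta/(3M\ell+3)$ adds at most $\delta/3$.

To generate the added elements, group them once by the dyadic range of $\pi_i(\tau)$. In each of the $O(\log m)$ groups, propose elements at the group's largest probability by geometric skips, and then thin the proposals. The number of proposals is a sum of independent Bernoulli variables with mean at most $2\tau K$. Also, $\mathbb E2^{|S|}\le e^K$ by Lemma S1(a). Hence, outside an event of probability $\delta/3$, every step costs $\tilde O(K)$. We abort otherwise. Including the first draw, the cost is $\tilde O(m+MK)$.

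*Step 2 (Improving the overestimates).* Start from $q=\mathbf 1$, and let $J=\max\{0,\lceil\log_2(m/k)\rceil\}$. In round $j=1,\dots,J$, use Step 1 to draw $2^jb$ sets, where $b=O(\log(m/\delta))$ is a sufficiently large integer. Then set
$$q_i=2\hat p_i+2^{-j}.$$
These numbers are at least $1/(2m)$.

Suppose the draws are exact and independent. The inequality $q_i\ge p_i$ is automatic if $p_i\le2^{-j}$. Otherwise, it fails with probability at most $e^{-b/8}$ by the Chernoff bound. Since $\mathbb E2^{|S|}\le e^k$, all draws have size $\tilde O(k)$ with high probability. The new overestimates then have sum $\tilde O(k+m2^{-j})$. Thus round $j$ costs
$$\tilde O\big(m+2^j(k+m2^{-j+1})\big)=\tilde O(m).$$

*Step 3 (Conclusion).* After the last round, $K=\tilde O(k)$, and Step 1 supplies the $M$ draws. Allowing total error $\delta/(J+1)$ in each round and in this last stage proves the theorem. ∎

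### S2.3 Proposition 1

Put $c=1-1/\lambda$ and $V_i=e^{q_i}c^{X_i}$, so that $\hat g^{\mathrm{DB}}(z)=g(W\odot z)\prod_iV_i$. The Poisson generating function gives $\mathbb EV_i=\mathbb E[V_iW_i]=1$, which proves unbiasedness. It also gives
$$\big(\mathbb EV_i^2,\ \mathbb E[V_i^2W_i],\ \mathbb E[V_i^2W_i^2]\big)=e^{q_i/\lambda}\Big(1,\ c,\ c^2+\frac1{\lambda q_i}\Big).$$
For independent $S,S'\sim\mu$, it follows that
$$\frac{\mathbb E[\hat g^{\mathrm{DB}}(\mathbf 1)^2]}{Z^2}=e^{K/\lambda}\,\mathbb E\Big[c^{|S'|}\prod_{i\in S}\Big(c+\frac{\mathbf 1[i\in S']}{c\lambda q_i}\Big)\Big].$$
Let $b_i=p_i/(c\lambda q_i)\le1$. Apply Lemma S1(a) first to $S$, and then to $S'$ with $z_i=ce^{b_i}$. The logarithm of the last display is at most
$$\frac K\lambda-\frac1\lambda\sum_ip_i+\sum_ip_i\big(ce^{b_i}-1\big).$$
Since $e^{b_i}\le1+b_i+b_i^2$, this is at most
$$\frac1\lambda\sum_i\Big(q_i-2p_i+\frac{p_i^2}{q_i}\Big)+\frac1{\lambda(\lambda-1)}\sum_i\frac{p_i^3}{q_i^2},$$
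which is the stated bound. ∎

### S2.4 Theorem 3

We analyze the algorithm with exact independent draws. As long as the expected-size bounds below hold, Theorem 2 implements these draws with total coupling error at most $1/100$. We abort if the cost exceeds the claimed bound.

*Step 1 (One round).* Consider a round whose current distribution has marginals $p_i$ with $\sum_ip_i\le\kappa$. By Bernstein's inequality, with probability at least $1-1/(100R)$,
$$|\hat p_i-p_i|\le\tfrac12\sqrt{p_i\beta}+\tfrac18\beta\quad\text{for all }i.\tag{S.3}$$
On this event,
$$\tfrac12(p_i+\beta)\le q_i\le2(p_i+\beta),\qquad(q_i-p_i)^2\le2\beta(p_i+\beta)\le4\beta q_i.$$
In particular, $K\le2(\kappa+\beta s)\le4\kappa$ and $p_i\le2q_i$. Since $s>s_0$, we also have $\lambda\ge4$. Proposition 1 bounds the logarithm of the relative second moment by
$$\frac{4\beta s}\lambda+\frac{8\kappa}{\lambda^2}=64\beta\kappa+\frac{2048\kappa^3}{s^2}\le v.\tag{S.4}$$
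Furthermore, $\mathbb EN=\lambda K\le s/4$, so
$$\mathbb P(N>s/2)\le e^{s/4}2^{-s/2}\le e^{-s_0/11}\le\frac1{100R}.$$
The round costs $\tilde O(s+\kappa/\beta)=\tilde O(s+k^2/\varepsilon^2)$.

*Step 2 (All rounds).* Let $a_j(S)$ be the coefficients after round $j$, and put
$$Z_j=\sum_Sa_j(S),\qquad H_j=\sum_S|S|\,a_j(S).$$
For the analysis, stop the process if $Z_j=0$, if $H_j>\kappa Z_j$, or if a round has failed to halve the number of variables. Also stop it before an update for which (S.3) fails. At most $R$ updates occur.

Unbiasedness holds for every $q$, so both stopped sequences are nonnegative martingales. By (S.4), $\mathbb EZ_j^2\le e^{Rv}Z^2$. The maximal inequalities give
$$\mathbb P\Big(\max_j|Z_j-Z|>\frac{\varepsilon Z}4\Big)\le\frac{16(e^{Rv}-1)}{\varepsilon^2}\le\frac1{100},\qquad\mathbb P\Big(\max_jH_j>100kZ\Big)\le\frac1{100}.$$
Outside these two events, $Z_j\ge Z/2$ and $H_j\le\kappa Z_j$ throughout. Thus, with probability at least $0.96$, the loop finishes without being stopped. Its output has at most $s_0$ variables, coefficients $a_*$ with sum $Z_*\in(1\pm\varepsilon/4)Z$, and a distribution $\mu_*$ of expected size at most $\kappa$.

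*Step 3 (The annealing target).* Draw $B\sim\mu_*$, and define
$$F(\theta)=\sum_S\mu_*(S)e^{-\theta|S\triangle B|},\qquad\theta_*=\log(1000m/\varepsilon).$$
We have $F(\theta_*)\ge\mu_*(B)$. Summing over $B$ first gives
$$\mathbb E\,\frac{F(\theta_*)}{\mu_*(B)}\le(1+e^{-\theta_*})^m\le1+\frac\varepsilon{500}.$$
By Markov's inequality, with probability at least $0.98$, both $|B|\le100\kappa$ and
$$\frac{Z_*}{1+\varepsilon/5}\le\frac{a_*(B)}{F(\theta_*)}\le Z_*.\tag{S.5}$$

*Step 4 (Annealing and conclusion).* The law proportional to $\mu_*(S)e^{-\theta|S\triangle B|}$ is a tilt. Under it, the mean of $|S\triangle B|$ is nonincreasing in $\theta$. For all $\theta\ge0$ we therefore have $\mathbb E_\theta|S|\le2|B|+\kappa\le201\kappa$. Lemma S1(c), applied to a vector of signs, gives
$$(\log F)''(\theta)=\operatorname{Var}_\theta|S\triangle B|\le201\kappa.$$
Let $L=\lceil\theta_*\sqrt{201\kappa}\rceil$ and $\Delta=\theta_*/L$. At parameter $\theta$, the variable $e^{-\Delta|S\triangle B|}$ has mean $F(\theta+\Delta)/F(\theta)$. Its relative second moment is
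$$\frac{F(\theta+2\Delta)F(\theta)}{F(\theta+\Delta)^2}\le e^{201\kappa\Delta^2}\le e.$$
Average it over $M=\lceil10^4L/\varepsilon^2\rceil$ fresh draws at each $\theta=0,\Delta,\dots,(L-1)\Delta$. The product $\hat F$ of these averages has mean $F(\theta_*)$ and relative variance at most $(1+2/M)^L-1\le4L/M$. By Chebyshev's inequality, it has relative error at most $\varepsilon/5$ with probability at least $0.99$.

Return $\hat Z=a_*(B)/\hat F$. Step 2 and (S.5) give $\hat Z\in(1\pm\varepsilon)Z$ with overall probability above $3/4$. By Theorem 2, annealing costs $L\cdot\tilde O(s_0+M\kappa)=\tilde O(k^2/\varepsilon^2)$. ∎

### S2.5 Corollary 1

Assumption 1 follows from (F1). The greedy algorithm finds $k=r$ with $m$ queries, and a coefficient requires one query. It remains to verify Assumption 2(2).

Absorb $y$ into $w$, and let $T$ be the support of $w$, of size $s$. With $s$ queries, the greedy algorithm finds a basis $B\subseteq T$ or shows that none exists. If $s=r$, return $B$.

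Otherwise, the complements $T\setminus B$ are the bases of the dual of the restriction to $T$, with weights $1/w_i$. By (F1) and (F2), their down-up walk mixes in $O(s\log(s/\delta))$ steps. A step adds a uniform $e\in T\setminus B$ to $B$. It then removes an element $f$ of the unique circuit of $B+e$, chosen with probability proportional to $1/w_f$.

To choose $f$, order $B+e$ by independent exponential clocks with rates $1/w_i$. The first circuit element in this order has the required law. It is the last element of the shortest prefix whose removal leaves an independent set, so binary search finds it with $O(\log m)$ queries. Theorems 2 and 3 now apply. ∎

### S2.6 Corollary 2

*Step 1 (Contracting reliable connections).* We use a sampling argument in the style of Karger, Klein and Tarjan (1995). Let each edge $e$ arrive at an independent exponential time of rate $\rho_e=-\log\phi_e$. The set $S(t)$ of edges present at time $t$ has the law of the surviving edges when $t=1$.

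Put $b=\lceil\log_2(4m/\varepsilon)\rceil$, and let $\sigma_e$ be the probability that $S(1/b)$ connects the endpoints of $e$. Components merge at a nonincreasing rate, and there are fewer than $n$ mergers. Hence
$$\frac1b\sum_e\rho_e(1-\sigma_e)\le n.$$
From $O(\log m)$ simulations of $S(1/b)$, we obtain an edge set $D$ that, with probability at least $0.99$, contains all edges with $\sigma_e\ge3/4$ and none with $\sigma_e<1/2$. Then $\sum_{e\notin D}\rho_e\le4bn$.

Let $\mathcal A$ be the event that $S=S(1)$ connects the endpoints of every edge in $D$. Since $S(1)$ is distributed as a union of $b$ independent copies of $S(1/b)$, we have $\mathbb P(\mathcal A)\ge1-m2^{-b}\ge1-\varepsilon/4$. On $\mathcal A$, $\operatorname{comp}(S)=\operatorname{comp}(S\cup D)$. Both $\mathbf 1_{\mathcal A}$ and $\gamma^{\operatorname{comp}(S\cup D)-1}$ are increasing in $S$, so Harris's inequality gives
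$$(1-\varepsilon/4)\operatorname{Rel}_\gamma(G/D)\le\operatorname{Rel}_\gamma(G)\le\operatorname{Rel}_\gamma(G/D).$$
We may therefore work with the contracted graph $G/D$, with loops deleted.

*Step 2 (Log-concavity and expected size).* On this graph, take
$$a(S)=\gamma^{\operatorname{comp}(S)-1}\prod_{e\in S}(1-\phi_e)\prod_{e\notin S}\phi_e.$$
Assumption 1 follows from (F1), with a limit for $\gamma=0$. A coefficient can be evaluated in linear time.

Given the other edges, an edge whose endpoints are already connected is present with probability $1-\phi_e\le\rho_e$. The expected number of non-bridges in $S$ is thus at most $4bn$. There are fewer than $n$ bridges, so $k=(4b+1)n$ is valid.

*Step 3 (The sampling routine).* A tilt with support $T$ of size $s$ gives $S\subseteq T$ a weight proportional to $\gamma^{\operatorname{comp}(S)-1}y^S$, for some positive $y_e$. If $\gamma=0$ and $T$ does not connect the graph, report zero. Otherwise, discard isolated vertices and let $Q=T\setminus S$. With $\operatorname{rk}^*$ denoting the cographic rank on $T$, the weight is proportional to
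$$\omega(Q)=\gamma^{|Q|-\operatorname{rk}^*(Q)}\prod_{e\in Q}y_e^{-1}.$$

Following Anari et al. (2021) and Chen, Guo, Zhang and Zou (2024), add $s$ dummy elements. Give each $s$-element set with edge part $Q$ the weight $\omega(Q)/\binom s{|Q|}$. The edge part then has the desired law. The generating polynomial is log-concave by (F1), again with a limit for $\gamma=0$. By (F2), the down-up walk started from $Q=\emptyset$ mixes in $O(s\log(s/\delta))$ steps.

A down move frees a dummy or inserts an edge into the graph $T\setminus Q$. In the following up move, each free dummy has relative weight $1/\binom s{|Q|}$. Each non-bridge $e$ of $T\setminus Q$ has relative weight $y_e^{-1}/\binom s{|Q|+1}$, and a bridge has this weight multiplied by $\gamma$. Lemma S3 implements each step in polylogarithmic amortized time.

This verifies Assumption 2. Theorem 3, run at accuracy $\varepsilon/4$ with a constant number of repetitions, proves the first claim.

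*Step 4 (Forests).* Weighted forests arise on replacing $y$ by $\gamma y$, normalizing, and letting $\gamma\to0$. Both log-concavity statements pass to this limit, and $k=n$ is valid without contraction. Start the walk of Step 3 from $Q=T$. After a down move, $T\setminus Q$ has at most one cycle. If it has one, the up move chooses a non-bridge with probability proportional to $y_e^{-1}$. Otherwise, all edges and free dummies are available, with the weights of Step 3 and no factor $\gamma$. Lemma S3 and Theorem 3 apply as before. ∎

## S3 Intermediate lemmas

Parts (a) and (b) of the first lemma are forms of entropic independence (Anari, Jain, Koehler, Pham and Vuong, 2022). The row inequality in part (c) takes the place of negative correlation.

**Lemma S1 (Consequences of log-concavity).** *Suppose Assumption 1 holds, and let $C$ be the covariance matrix of the indicators $\mathbf 1[i\in S]$.*

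(a) *For $z\ge0$, $\mathbb E_\mu z^S\le\exp\{\sum_ip_i(z_i-1)\}$.*

(b) *If $\nu\ll\mu$ has marginals $p_i'$, then $\sum_id(p_i',p_i)\le\mathrm{KL}(\nu\|\mu)$.*

(c) *We have $C\preceq\operatorname{diag}(p)$ and, for every $i$,*
$$\sum_{j\ne i:\ p_j>0}\frac{C_{ij}^2}{p_j}\le p_i^2(1-p_i).$$

**Proof.** Discard elements with $p_i=0$. At $\mathbf 1$, the gradient of $\log g$ is $p$ and its Hessian is $C-\operatorname{diag}(p)$. Concavity gives (a) and the first claim in (c).

For (b), take $z_i=p_i'/p_i$ in the variational inequality $\mathrm{KL}(\nu\|\mu)\ge\mathbb E_\nu\log z^S-\log\mathbb E_\mu z^S$, and use (a).

Finally, the matrix with entries $\bar C_{ij}=C_{ij}/\sqrt{p_ip_j}$ has its eigenvalues in $[0,1]$, so $\bar C^2\preceq\bar C$. Since $\bar C_{ii}=1-p_i$,
$$\sum_{j\ne i}\bar C_{ij}^2\le\bar C_{ii}-\bar C_{ii}^2=p_i(1-p_i).$$
Multiplying by $p_i$ completes the proof. ∎

**Lemma S2 (Stability of marginals).** *Suppose Assumption 1 holds and $\tau\ge16$. With probability at least $1-me^{-\tau/16}$, the process of Section S1.2 satisfies $p_j(t,T_t)\le8/t$ for all $t\in[\tau,t_1]$ and all $j\in A(t,T_t)$.*

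**Proof.** Work in the reversed time $x=\log(t_1/t)$, with right-continuous paths. Let $p_i$, $C_{ij}$ and $A$ refer to the current conditional law and active set. Put
$$\alpha=\frac\tau{16},\qquad u_i=\frac{\pi_i(t)\,p_i}{q_i}.$$
Initially $u_i\le1$, and $u_j=tp_j$ when $j$ is active. Let $\zeta$ be the first time at which $\max_ju_j\ge8$. Before $\zeta$, every $j\in A$ satisfies
$$p_j\le\frac8t\le\frac12,\qquad\frac{p_j}{1-p_j}\le\frac{16}t\le\frac1\alpha.\tag{S.6}$$

Fix $i$. A zero marginal stays zero, so suppose $p_i>0$. Between deletions, the logarithm of each active weight grows at unit rate. Hence
$$\frac{dp_i}{dx}=\sum_{j\in A}C_{ij},\qquad\frac{d\log\pi_i}{dx}=-\mathbf 1[i\in A].$$
An element $j\in A$ is deleted at rate $1-p_j$. Its deletion conditions on $j\notin S$, which multiplies $p_i$ by $1+\xi_j$, where
$$\xi_j=-\frac{C_{ij}}{p_i(1-p_j)}\ge-1.$$
The space-time generator $\mathcal L$ of the process therefore satisfies
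$$\frac{\mathcal Lu_i^\alpha}{u_i^\alpha}=\sum_{j\in A}(1-p_j)\big\{(1+\xi_j)^\alpha-1-\alpha\xi_j\big\}-\alpha\mathbf 1[i\in A].$$
Thus the drift cancels the first-order effect of every deletion.

If $i\in A$, then $\xi_i=-1$ and the term $j=i$ equals $(1-p_i)(\alpha-1)$. It is absorbed by the final term $-\alpha$.

For $j\ne i$, the trivial bound $C_{ij}\ge-p_ip_j$ and (S.6) give $\alpha\xi_j\le1$. Consequently,
$$(1+\xi_j)^\alpha\le e^{\alpha\xi_j}\le1+\alpha\xi_j+\alpha^2\xi_j^2.$$
By (S.6) and Lemma S1(c),
$$\frac{\mathcal Lu_i^\alpha}{u_i^\alpha}\le\alpha^2\sum_{j\in A\setminus\{i\}:\ p_j>0}\frac{p_j}{1-p_j}\cdot\frac{C_{ij}^2}{p_i^2p_j}\le\frac{16\alpha^2}t.$$

It follows that $u_i^\alpha\exp\{-\int_0^x16\alpha^2t^{-1}\,dx'\}$, stopped at $\zeta$, is a nonnegative supermartingale with initial value at most one. Up to the time at which $t=\tau$, the integral is at most $16\alpha^2/\tau=\alpha$. The probability that $\zeta$ occurs by then with $u_i\ge8$ is thus at most $(e/8)^\alpha\le e^{-\alpha}$. A union bound over $i$ proves the lemma. ∎

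**Lemma S3 (Sampling bridges and non-bridges).** *A subgraph of a multigraph with $s$ positively weighted edges can be maintained under insertions and deletions in amortized time polylogarithmic in $s$. Within the same time, one can compute the total weight of its bridges or of its non-bridges, and draw an edge from either class with probability proportional to its weight.*

**Proof.** We may assume the graph is simple, by subdividing each edge and assigning its weight to one piece. Run the algorithm of (F3), and mirror its forest in top trees of logarithmic height (Alstrup et al., 2005).

For each cluster, store two arrays indexed by level. They give the total weight of its edges of that level on the cluster path and off it. When clusters are joined, the parent's arrays are sums of the children's arrays.

A path operation applies a single map to all levels on an exposed path. We apply that map to the root's on-path array and record it as pending. Pending maps are composed and passed to the path children when a cluster is split or visited. Each join or split takes $O(\log s)$ time, and each link, cut or exposure uses $O(\log s)$ of them.

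The root arrays give the weight of each class in each tree. To draw a forest edge, descend from the root, choosing each child in proportion to its weight in the desired class. Balanced search trees over the roots and over the non-forest edges, all of which are non-bridges, complete the structure. ∎
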